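\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}

\title{Non-Migratory Machine Minimization via Rejections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jobs with deadlines arrive online and must all be completed on as few identical machines as possible. A job may be preempted, but it may never change machines. Chen, Megow and Schewior showed that $\Omega(\log n)$ machines can be needed for $n$ jobs even when the offline optimum $m$ is a constant, and no upper bound sublinear in $n$ was known. We show that the right answer, for every $m\ge2$, is
\[
\Theta\big(m\cdot(1+\min\{\log(n/m),\ \log\log 2P\})\big),
\]
where $P$ is the ratio of the largest to the smallest job size. The upper bound is deterministic, and the lower bound allows randomization. With speed $1+\e$, the right answer is $\Theta(m\log\log(1/\e))$, down from $O(m/\e^2)$. Our main tool is an algorithm that follows a migratory schedule without migrating, at the price of rejecting half of the jobs.
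\end{abstract}

\section{Introduction}

Suppose that jobs with hard deadlines arrive over time, and that we must finish all of them on as few identical machines as we can. Job $j$ becomes known at its release time $r_j$, needs $p_j$ units of processing, and is due at time $d_j$. It may be preempted, but once it has run on a machine it must stay there: the schedule is \emph{non-migratory}. The benchmark is the least number $m$ of machines on which an offline scheduler, which may migrate jobs, can meet all deadlines. We write $n$ for the number of jobs and $P=\max_jp_j/\min_jp_j$.

An online algorithm that may migrate jobs needs only $O(m\log\log m)$ machines~\cite{IMPS}, and an offline algorithm that may not needs only $O(m)$~\cite{KP}. The two restrictions together cost much more. For an idea of the difficulty, take several pending jobs of very different lengths, each short enough to fit into the slack of the next. One machine can finish them all. But an online algorithm may have been led to scatter them over all its machines, and then a long job with almost no slack has nowhere to go. Chen, Megow and Schewior~\cite{CMS16} proved that $\Omega(\log n)$ machines can be needed when $m=3$. They gave algorithms for several special classes of instances, and the general case remained open. To our knowledge no bound sublinear in $n$ was known, even for constant $m$, and the best bound in terms of $P$ was $O(m\log P)$.

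Non-preemptive flow-time minimization has a similar obstacle, in that an irrevocable decision about one job may ruin many later ones. Gupta, Kumar and Li~\cite{GKL} overcame it in the \emph{rejection model} of Choudhury et al.~\cite{CDGK}. They simulate a schedule that is allowed to preempt. The real schedule follows the simulation, rejects the jobs for which it cannot do so, and charges each such rejection to other jobs. We apply this idea with migration in the place of preemption. Although our problem does not allow rejections, a job that is rejected on arrival can be offered to a fresh set of machines.

\subsection{Our Results}

We determine the number of machines needed, up to a constant factor, as a joint function of $m$, $n$ and $P$.

\begin{theorem}[Main Theorem]\label{thm:main}
There is a deterministic non-migratory online algorithm that meets all deadlines using
\[
O\big(m\cdot(1+\min\{\log(n/m),\ \log\log 2P\})\big)
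\]
machines, without knowing $m$, $n$ or $P$. Conversely, let $m\ge2$ and $k\ge1$ be integers. Every non-migratory online algorithm, even a randomized one, uses at least $mk/6$ machines in expectation on some instance that is feasible on $m$ machines and has $n\le m2^k$ and $P\le 2^{2^{k+2}}$.
\end{theorem}

Thus the competitive ratio is $\Theta(\log n)$ in terms of $n$ alone, and $\Theta(\log\log P)$ in terms of $P$ alone. The restriction $m\ge2$ is necessary, since earliest-deadline-first is optimal on one machine.

The dependence on $n$ and $P$ disappears under resource augmentation. Chan, Lam and To~\cite{CLT} showed that $O(m/\e^2)$ machines of speed $1+\e$ suffice. We improve the dependence on $\e$ doubly exponentially, which is best possible.

\begin{theorem}[Extra Speed]\label{thm:speed}
For $0<\e\le1/4$, there is a deterministic non-migratory online algorithm that meets all deadlines using $O(m\log\log(1/\e))$ machines of speed $1+\e$. For $m\ge2$ and small $\e$, every such algorithm, even a randomized one, needs $\Omega(m\log\log(1/\e))$ machines.
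\end{theorem}

Finally, we obtain a bound in the rejection model itself. It is tight whenever $\e\le1/\log 4m$.

\begin{theorem}[Rejections]\label{thm:reject}
For $0<\e\le1/2$, there is a deterministic non-migratory online algorithm that rejects at most an $\e$-fraction of the jobs, each on arrival, and meets all other deadlines using $O(m(\log(1/\e)+\log\log4m))$ machines. For $m\ge2$ and small $\e$, every such algorithm needs $\Omega(m\log(1/\e))$ machines.
\end{theorem}

\subsection{Our Techniques}

The difficult jobs are those with little slack. For these we maintain two schedules, as in~\cite{GKL}: a migratory schedule $\A$ on $M$ machines, which exists only in the background, and the real schedule $\B$.

When a job arrives, $\B$ wants to put it on a machine whose longer jobs can afford to pause while it runs. It would be natural to choose jobs that $\A$ pauses during the new job's window, but this window lies in the future. So we look at the \emph{preceding} interval of the same length instead. At most $2M$ jobs ran for more than half of that interval. Each of the other long jobs was recently paused by $\A$, and a covering argument shows that it can afford the new pause as well.

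This leaves the shorter jobs that are already present, and these may block every machine. In that case $\B$ rejects the new job and charges it to the jobs that block it. A short job can block only $O(m)$ longer ones, because they all compete for the time around its deadline. Hence a pool of $O(M+m)$ machines rejects at most half of its jobs. After about $\log(n/m)$ pools, the remaining jobs can have one machine each. This halving is the argument of Irani~\cite{Irani} for coloring inductive graphs online, and our task is to produce a suitable graph.

To avoid paying for both the migratory competitive ratio and the number of pools, we put jobs into the doubly exponential buckets of relative slack introduced by Im et al.~\cite{IMPS}. Within one bucket, $O(m)$ machines suffice and nothing is rejected. The jobs that are too tight for the first few buckets are handled together. They have a simple background schedule with $M=O(m)$, and only they pass through many pools.

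The lower bound uses the recursive pattern of~\cite{CMS16}: two nested copies of an instance, followed by a long job. We replace the adaptive adversary by a fair coin, and arrange the jobs so that two offline machines suffice. The new analysis scales with $m$, controls $P$, and tolerates extra speed.

\subsection{Related Work}

Most work on machine minimization allows migration. The offline problem is then solved by a maximum flow computation~\cite{Horn}. Phillips et al.~\cite{PSTW} gave an $O(\log P)$-competitive online algorithm. Chen, Megow and Schewior obtained ratios $O(\log n)$~\cite{CMS14} and $O(\log m)$~\cite{CMS18}. Azar and Cohen~\cite{AC} improved this to $O(\log m/\log\log m)$, and Im et al.~\cite{IMPS} to $O(\log\log m)$. These results all concern the migratory problem.

Offline, Kalyanasundaram and Pruhs~\cite{KP} showed that forbidding migration costs a constant factor; see Megow and Zondervan~\cite{MZ} for recent progress on the constant. So our ratios also hold, up to constants, against the non-migratory optimum. Online, Chan, Lam and To~\cite{CLT} showed that $m$ machines of speed $3+2\sqrt2$ suffice, and traded speed for machines as described above. The work closest to ours is~\cite{CMS16}. Besides the lower bound, it gives non-migratory algorithms with ratio $O(1)$ for loose jobs and for agreeable instances, and with ratio $O(\log m)$ for laminar instances. If preemption is forbidden too, no ratio sublinear in $n$ is possible~\cite{Saha}.

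The rejection model was introduced for load balancing and maximum flow-time~\cite{CDGK}. Constant ratios for non-preemptive weighted flow-time were obtained in~\cite{GKL} and by Lucarelli et al.~\cite{LMTST}.

\section{Definitions and Preliminaries}

Jobs are numbered in order of arrival, and ``earlier'' and ``later'' refer to this order. All data are rational, and logarithms are binary. Job $j$ has \emph{window} $I_j=[r_j,d_j)$ of \emph{length} $L_j=d_j-r_j$, \emph{laxity} $\ell_j=L_j-p_j\ge0$, and \emph{relative laxity} $\rho_j=\ell_j/L_j$. It is \emph{tight} if $\rho_j\le1/2$, and \emph{loose} otherwise. It is \emph{live} at every time in $I_j$, even if it has been finished or rejected. Its \emph{range} is the interval $[\ell_j,L_j]$.

A set of jobs is \emph{feasible on $m$ machines} if some migratory schedule on $m$ unit-speed machines meets all its deadlines. An algorithm pays for every machine that it ever uses. A randomized algorithm must meet the deadlines for every outcome of its random choices.

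We use three published results. The last one is needed only for Theorem~\ref{thm:reject}.

\begin{theorem}[\cite{CMS18}]\label{thm:load}
A set of jobs is feasible on $m$ machines if and only if every finite union $T$ of intervals satisfies
$\sum_j\max\{0,|I_j\cap T|-\ell_j\}\le m|T|$.
\end{theorem}

We call the $j$-th summand the \emph{contribution} of $j$ to $T$.

\begin{theorem}[\cite{CMS16}]\label{thm:loose}
There is a deterministic non-migratory online algorithm that uses $O(m)$ machines on every set of loose jobs that is feasible on $m$ machines.
\end{theorem}

\begin{theorem}[\cite{IMPS}]\label{thm:imps}
There is a deterministic migratory online algorithm that uses $O(m)$ machines on every set of jobs that is feasible on $m$ machines and has $\rho_j\le1/m$ for all $j$.
\end{theorem}

We also use the standard \emph{covering fact}: a finite family of intervals has a subfamily with the same union in which no point is covered more than twice. Any minimal subfamily with that union will do.

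The next lemma says that few tight jobs can be live at the same time and at the same scale. Load arguments of this kind appear in~\cite{CMS18,IMPS}.

\begin{lemma}[Few Jobs per Scale]\label{lem:scale}
Let $J$ be feasible on $m$ machines, with $\rho_j\le\rho\le1/2$ for all $j\in J$. For every time $t$, every $x>0$ and every integer $c\ge0$, at most $8(c+1)m$ jobs live at $t$ have a range that meets $[x,x/\rho^c]$.
\end{lemma}

\begin{proof}
First let $c=0$ and $T=[t-2x,t+2x)$. Consider a job live at $t$ with $\ell_j\le x\le L_j$. If $L_j\le2x$, then $I_j\subseteq T$ and $j$ contributes $p_j\ge x/2$. Otherwise $|I_j\cap T|\ge2x$ and $j$ contributes at least $x$. The total contribution is at most $4xm$, so there are at most $8m$ such jobs.

For general $c$, since $\ell_j\le\rho L_j$, a range cannot lie strictly between two consecutive points of $x,x/\rho,\dots,x/\rho^c$. So a range that meets $[x,x/\rho^c]$ contains one of these $c+1$ points.
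\end{proof}

\section{Algorithm for a Single Bucket}\label{sec:alg}

In this section and the next, $J$ is a set of $n$ tight jobs, and $m$ is a known integer such that $J$ is feasible on $m$ machines. We first describe the background schedule $\A$, and then the real algorithm $\B$.

At each time, $\A$ marks every live job as \emph{active} or \emph{passive}. It does so online, changing the marks finitely often. We call $\A$ a \emph{background schedule of width $M$} if
\begin{enumerate}
\item at most $M$ jobs are active at any time, and
\item every job $j$ is passive for a total time of at most $\ell_j/16$.
\end{enumerate}
In other words, $\A$ is a migratory schedule on $M$ machines that uses only a small part of each laxity. The algorithm $\B$ works with any background schedule. For the main theorem we need two particular ones.

\begin{itemize}
\item We call $J$ \emph{narrow} if, for some $\rho\le1/2$, all its jobs satisfy $\rho^2<\rho_j\le\rho$. In this case the $2^{18}m$ live jobs with the shortest windows are active, with ties broken by order of arrival. If fewer jobs are live, all of them are active.
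\item For a known $\lambda\ge1$, we call $J$ \emph{$\lambda$-sparse} if $n\le\lambda m$ and all its jobs satisfy $\rho_j\le1/(16\lambda)$. In this case a live job $j$ is passive exactly when at least $m$ live jobs have length at most $\ell_j/(16\lambda)$.
\end{itemize}

\subsection{The Final Algorithm $\B$}

Suppose that job $j$ arrives, and let $W_j=[r_j-L_j,r_j)$. Let $g$ be an earlier job that is live at $r_j$.
\begin{itemize}
\item $g$ is a \emph{long blocker} of $j$ if $L_g\ge L_j$, and either $\ell_g\le4L_j$ or $g$ was active during more than half of $W_j$.
\item $g$ is a \emph{short blocker} of $j$ if $L_g<L_j$ and $d_g>r_j+\ell_j/2$.
\end{itemize}
Both conditions can be checked at time $r_j$.

The algorithm $\B$ has $K$ \emph{pools} of $2M+40m$ machines each, and the machines are numbered pool by pool. It assigns $j$ to the first machine that holds no blocker of $j$. If there is none, it rejects $j$. At every time, each machine processes a job of smallest length among its unfinished live jobs. The simulation of $\A$ continues on all of $J$, including the rejected jobs.

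\section{Analyzing the Single-Bucket Algorithm}

There are three things to show. In \S\ref{sec:rej} we show that $\B$ rejects few jobs, and in \S\ref{sec:delay} that it finishes the others on time. Both parts hold for any background schedule of width $M$. In \S\ref{sec:passive} we verify that the two rules above give background schedules of width $O(m)$.

\subsection{Bounding the Number of Rejected Jobs}\label{sec:rej}

We count the long blockers from the side of the job that is blocked, and the short blockers from the side of the job that blocks.

\begin{claim}\label{clm:long}
Every job $j$ has at most $2M+24m$ long blockers.
\end{claim}

\begin{proof}
The total active time of all jobs during $W_j$ is at most $ML_j$. So at most $2M$ jobs are active during more than half of $W_j$. Every other long blocker is live at $r_j$ and has a range that meets $[L_j,4L_j]$. Lemma~\ref{lem:scale}, with $\rho=1/2$ and $c=2$, allows $24m$ of these.
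\end{proof}

\begin{claim}\label{clm:short}
Every job $g$ is a short blocker of at most $16m$ jobs.
\end{claim}

\begin{proof}
Let $g$ be a short blocker of $j$. Since $r_g\le r_j<d_g$ and $L_g<L_j$, job $j$ is live at time $d_g$. Moreover $\ell_j<2(d_g-r_j)\le2L_g$. So the range of $j$ meets $[L_g,2L_g]$. Apply Lemma~\ref{lem:scale} at time $d_g$, with $\rho=1/2$ and $c=1$.
\end{proof}

\begin{theorem}[Few Rejections]\label{thm:few}
The algorithm $\B$ rejects at most $n/2^K$ jobs. If $J$ is narrow and $K=2$, it rejects none.
\end{theorem}

\begin{proof}
Let $n_i$ be the number of jobs that are not assigned to any of the first $i$ pools, so $n_0=n$. Each such job has a blocker on every machine of pool $i$. By Claim~\ref{clm:long}, at least $16m$ of these are short blockers. Pool $i$ receives $n_{i-1}-n_i$ jobs, so Claim~\ref{clm:short} gives
\[
16m\cdot n_i\le16m\cdot(n_{i-1}-n_i).
\]
Hence $n_i\le n_{i-1}/2$, which proves the first statement.

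Now let $J$ be narrow. A short blocker $g$ of $j$ is live at $r_j$ and satisfies $L_j>L_g>\ell_j/2\ge\rho^3L_j$. By Lemma~\ref{lem:scale} with $c=3$, there are at most $32m$ of them. So $j$ has at most $2M+56m$ blockers in all, which is fewer than the number of machines in two pools.
\end{proof}

\subsection{Bounding the Delay of Accepted Jobs}\label{sec:delay}

We now charge the time for which a job waits in $\B$ to the time for which it is passive in $\A$.

\begin{lemma}\label{lem:delay}
Every job accepted by $\B$ finishes by its deadline.
\end{lemma}

\begin{proof}
Fix an accepted job $j$. Call another job $g$ on the same machine a \emph{rival} if $L_g\le L_j$ and $I_g$ meets $I_j$. While $j$ is live and unfinished, it is processed unless some rival is live. So it suffices to show that the windows of the rivals cover at most $\ell_j$ of $I_j$.

Suppose that the rival $g$ is earlier than $j$. Then $g$ is live at $r_j$ and is not a blocker of $j$. If $L_g=L_j$, it would be a long blocker. Hence $L_g<L_j$, and therefore $d_g\le r_j+\ell_j/2$.

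Suppose instead that $g$ is later than $j$. Then $j$ is live at $r_g$ and is not a long blocker of $g$. So $\ell_j>4L_g$, and $j$ is active during at most half of $W_g$. If $r_g-L_g<r_j$, we again get $d_g<r_j+2L_g<r_j+\ell_j/2$.

The rivals considered so far cover at most the first $\ell_j/2$ of $I_j$. Every remaining rival $g$ has $W_g\subseteq I_j$, so $j$ is passive during at least half of $W_g$. It is therefore passive during at least a quarter of the interval $U_g=W_g\cup I_g$. By the covering fact, the union of these intervals has measure at most $2\cdot4$ times the passive time of $j$. This is at most $\ell_j/2$.
\end{proof}

\subsection{Controlling the Passive Time}\label{sec:passive}

\begin{lemma}\label{lem:sparse}
If $J$ is $\lambda$-sparse, the second rule of \S\ref{sec:alg} is a background schedule of width $17m$.
\end{lemma}

\begin{proof}
The jobs of length at most $\ell_j/(16\lambda)$ have total length at most $n\ell_j/(16\lambda)\le m\ell_j/16$. Whenever $j$ is passive, at least $m$ of them are live. So $j$ is passive for time at most $\ell_j/16$.

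For the width, fix a time at which at least $m$ jobs are live, and let $x$ be the $m$-th smallest of their lengths. Fewer than $m$ live jobs have length below $x$. Any other active job $j$ has $L_j\ge x$ and $\ell_j<16\lambda x$, so its range meets $[x,16\lambda x]$. Lemma~\ref{lem:scale}, with $\rho=1/(16\lambda)$ and $c=1$, allows $16m$ of these.
\end{proof}

The next lemma is a variant, with room to spare in the laxity, of the analysis of shortest-job-first by Im et al.~\cite{IMPS}. We give a direct proof.

\begin{lemma}\label{lem:narrow}
If $J$ is narrow, the first rule of \S\ref{sec:alg} is a background schedule of width $2^{18}m$.
\end{lemma}

\begin{proof}
Fix a job $j$. Let $F$ be the set of jobs of length at most $L_j$ whose windows meet $I_j$. Let $E_y$ be the set of times at which at least $y$ jobs of $F$ are live. Job $j$ is passive only at times in $E_{2^{18}m}$.

The jobs of $F$ are tight and lie in an interval of length $3L_j$. Their lengths therefore sum to at most $6mL_j$, and so $|E_y|\le6mL_j/y$. We improve this bound using the following claim, which is proved below.

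\begin{claim}\label{clm:decay}
For every integer $y\ge4m$ we have $|E_{3y}|\le16\rho\,|E_y|$.
\end{claim}

Take $y=3\cdot2^{13}m$, so that $9y\le2^{18}m$. Two applications of the claim give
\[
|E_{2^{18}m}|\le|E_{9y}|\le(16\rho)^2\cdot\frac{6mL_j}{y}=\frac{\rho^2L_j}{16}\le\frac{\ell_j}{16}.\qedhere
\]
\end{proof}

\subsubsection{Proof of Claim~\ref{clm:decay}}

Let $T=E_{3y}$. Call $g\in F$ \emph{heavy} if $|I_g\cap T|\ge2\rho L_g$, and \emph{light} otherwise. A heavy job contributes at least $|I_g\cap T|/2$ to $T$, so
\[
\sum_{g\text{ heavy}}|I_g\cap T|\le2m|T|.
\]
Let $T'$ consist of the times in $T$ at which at most $4m$ heavy jobs are live. Then $|T'|\ge|T|/2$.

Fix $t\in T'$. At least $3y-4m\ge2y$ light jobs are live at $t$. So either $y$ of them satisfy $d_g-t\ge L_g/2$, or $y$ of them satisfy $t-r_g\ge L_g/2$. Let $U$ be the intersection of the windows of these $y$ jobs. Then $t\in U\subseteq E_y$. Among these jobs, let $g$ have the earliest deadline in the first case, and the latest release time in the second. In both cases $|U|\ge L_g/2$. Since $U\subseteq I_g$ and $g$ is light,
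\[
|U\cap T|\le2\rho L_g\le4\rho|U|.
\]
Only finitely many intervals $U$ arise, and they cover $T'$. Summing over a subfamily given by the covering fact, we get $|T|/2\le|T'|\le4\rho\cdot2|E_y|$. \qed

\section{Extension to General Instances}

We now prove the upper bounds in the three theorems. Loose jobs always go to the algorithm of Theorem~\ref{thm:loose}, on machines of their own. For $s\ge0$ let $\theta_s=2^{-2^s}$, and let \emph{bucket $s$} consist of the jobs with $\theta_{s+1}<\rho_j\le\theta_s$. Each bucket is narrow. By Theorem~\ref{thm:few} and Lemmas~\ref{lem:delay} and~\ref{lem:narrow}, a bucket that is known to be feasible on $\mu$ machines can be scheduled on $O(\mu)$ machines without rejections.

\subsection{Removing the Rejections}

\begin{lemma}\label{lem:promise}
Let $\mu,k\ge1$ be known integers. There is a non-migratory online algorithm that uses $O(\mu k)$ machines on every set of tight jobs that is feasible on $\mu$ machines and satisfies $n\le\mu2^k$ or $P\le2^{2^k}$.
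\end{lemma}

\begin{proof}
Schedule the buckets $0,\dots,k+1$ separately, on $O(\mu k)$ machines in total. The other jobs have $\rho_j\le\theta:=\theta_{k+2}$, and
\[
1/\theta\ge\max\{16\cdot2^k,\ 2\cdot2^{2^k}\}.
\]
We offer each of these jobs to a group of $16\mu$ machines. If one of them holds no live job, the new job runs there from its release time. Otherwise we pass the job on.

If $P\le2^{2^k}$, all lengths lie in $[p_{\min},p_{\min}/\theta]$, where $p_{\min}=\min_jp_j$. By Lemma~\ref{lem:scale}, at most $16\mu$ of these jobs are live at once, so none is passed on.

Otherwise $n\le\mu2^k$, and the jobs passed on form a $2^k$-sparse set, with $\mu$ in the role of $m$. We give them to $\B$ with $k$ pools and the background schedule of Lemma~\ref{lem:sparse}. This takes $74\mu k$ machines. By Theorem~\ref{thm:few}, at most $\mu$ jobs are rejected. Each is rejected on arrival, so we can run it on a machine of its own.
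\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
We remove the promise by doubling. When a tight job $j$ arrives, let $\mu_j$ be the least power of two such that the first $j$ jobs are feasible on $\mu_j$ machines. Let $k_j\ge1$ be the least power of two such that $j\le\mu_j2^{k_j}$ or the size ratio of the first $j$ jobs is at most $2^{2^{k_j}}$. Jobs with the same pair $(\mu_j,k_j)$ form a group, and each group gets its own copy of the algorithm of Lemma~\ref{lem:promise}. The promise holds, because a group is contained in the prefix that ends with its last job.

Let $\Lambda=1+\min\{\log(n/m),\log\log2P\}$, and let $\mu^*$ be the power of two in $[m,2m)$. Every $\mu_j$ has the form $\mu^*/2^i$ with $i\ge0$, and then $k_j\le2(\Lambda+i)$. Since the values $k_j$ are powers of two, the total number of machines is
\[
\sum_{i\ge0}O\big(m2^{-i}(\Lambda+i)\big)=O(m\Lambda).\qedhere
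\]
\end{proof}

\subsection{Using Extra Speed}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:speed}]
Running at speed $1+\e$ is the same as replacing each $p_j$ by $p_j/(1+\e)$. The new instance is still feasible on $m$ machines, and all its relative laxities are at least $\e/2$. So every tight job lies in a bucket $s\le\log\log(2/\e)$. Group the tight jobs by $\mu_j$ as above, and schedule each bucket of each group separately. Summing over the groups gives $O(m\log\log(1/\e))$ machines.
\end{proof}

\subsection{Keeping the Rejections}

For Theorem~\ref{thm:reject} we need a background schedule that does not depend on $n$. We obtain it from Theorem~\ref{thm:imps} and the following lemma. Related statements about reducing laxities appear in~\cite{CMS16,CMS18}.

\begin{lemma}\label{lem:shrink}
Let $J$ be a set of tight jobs that is feasible on $\mu$ machines. If every $p_j$ is increased to $L_j-\ell_j/16$, the resulting instance is feasible on $128\mu$ machines.
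\end{lemma}

\begin{proof}
Fix a finite union $T$ of intervals. Let work arrive at rate $32$ during $T$, and let $T^+$ be the set of times at which a unit-speed server is busy with this work. Define $T^-$ in the same way with time reversed. Then $T^*=T^+\cup T^-$ has measure at most $64|T|$.

If some $z\in I_j$ lies outside $T^*$, the forward server does all the work arriving in $[r_j,z)$ within that interval. The backward server does the same in $(z,d_j)$. Hence, whether or not such a $z$ exists,
\[
|I_j\cap T^*|\ge\min\{L_j,\ 32|I_j\cap T|\}.
\]
If $j$ contributes to $T$ in the new instance, then $|I_j\cap T|>\ell_j/16$, and so $|I_j\cap T^*|\ge2\ell_j$. In the original instance, $j$ then contributes at least $|I_j\cap T^*|/2\ge|I_j\cap T|/2$ to $T^*$. So the new contributions to $T$ sum to at most $2\mu|T^*|\le128\mu|T|$. Theorem~\ref{thm:load} completes the proof.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:reject}]
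Group the tight jobs by $\mu_j$, and consider the group with value $\mu$. Let $s$ be the least integer with $\theta_s\le1/(128\mu)$. Buckets $0,\dots,s-1$ take $O(\mu\log\log4\mu)$ machines. Lengthen the other jobs as in Lemma~\ref{lem:shrink}, and simulate the algorithm of Theorem~\ref{thm:imps} on them. Calling a job active while it is processed gives a background schedule of width $O(\mu)$. With $\lceil\log(1/\e)\rceil$ pools, $\B$ rejects at most an $\e$-fraction of these jobs. Summing over $\mu$ gives the stated bound.
\end{proof}

\section{Matching Lower Bounds}

We construct a random instance that ends with many unfinished jobs, called \emph{survivors}. The offline schedule can pause all the survivors, while the online algorithm has spread them over many machines. Fix an integer $q\ge1$, and let $\delta_0=1$ and $\delta_k=\delta_{k-1}^2/16$. Thus $\delta_k=16^{1-2^k}$.

\begin{lemma}\label{lem:lower}
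For every $k\ge0$ there is a random instance, with a time $\tau\in[0,1-\delta_k]$ and a set $S$ of survivors, such that (a)--(c) hold for every outcome and (d) holds.
\begin{enumerate}
\item[(a)] There are at most $q(2^k-1)$ jobs. They are released before $\tau$, have windows in $[0,1]$, and have sizes at least $\delta_k$.
\item[(b)] Every $j\in S$ satisfies $r_j+\ell_j+\delta_k\le\tau\le r_j+p_j-\delta_k$.
\item[(c)] There is a feasible migratory schedule on $2q$ unit-speed machines in which all machines are idle during $[\tau,\tau+\delta_k)$, and the last $q$ machines are idle from $\tau$ on.
\item[(d)] Let $0\le\e\le\delta_k/2$. Every deterministic non-migratory online algorithm with speed $1+\e$ that meets all deadlines runs the jobs of $S$ on at least $kq/2$ distinct machines in expectation.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=0$, take the empty instance and $\tau=0$. For $k\ge1$, write $\delta=\delta_{k-1}$, $\sigma=\delta/4$ and $\eta=\delta_k=\sigma\delta/4$.

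First release an \emph{outer} instance of level $k-1$, with time $\tau'$ and survivors $S'$. Then release an independent \emph{inner} instance of level $k-1$, scaled by $\sigma$ and shifted into $[\tau',\tau'+\sigma]$. Call its time $\tau''$ and its survivors $S''$. Finally, toss a fair coin.
\begin{itemize}
\item On heads, release nothing more. Set $\tau=\tau''$ and $S=S'\cup S''$.
\item On tails, release $q$ identical \emph{new} jobs at time $\tau''$, with size $p^*=\tau'+2\sigma-\tau''\ge\sigma$ and laxity $\eta$. Their deadline is $d^*=\tau'+2\sigma+\eta\le\tau'+\delta$. Set $\tau=\tau'+2\sigma-\eta$, and let $S$ consist of $S'$ and the new jobs.
\end{itemize}

In both cases $\tau'\le\tau$ and $\tau+\eta\le\tau'+\delta\le1$. Property~(a) follows by induction, and so does (b) for the jobs of $S'$. On heads, the jobs of $S''$ satisfy (b) with the larger margin $\sigma\delta=4\eta$. On tails, the new jobs satisfy (b) because $\tau''+p^*-\eta=\tau$ and $\tau''+2\eta\le\tau'+\sigma+2\eta\le\tau$.

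For (c), insert the inner schedule into the idle period $[\tau',\tau'+\delta)$ of the outer one. This suffices on heads. On tails, run the new jobs on the last $q$ machines during $[\tau'',\tau)$. Run their remaining $\eta$ units on the first $q$ machines during $[\tau+\eta,d^*)$. The interval $[\tau,d^*)$ lies in $[\tau'+\sigma,\tau'+\delta)$, where neither of the other two schedules uses any machine. So (c) holds.

It remains to prove (d). A survivor that has not started before $\tau$ can receive at most $(1+\e)(d_j-\tau)\le p_j-\delta_k+\e<p_j$ units of processing. So its machine is fixed before $\tau$. Apply this observation to the outer and inner instances. The set $X'$ of machines used for $S'$ is fixed before any inner job is released. The set $X''$ of machines used for $S''$ is fixed before the coin has any effect. By induction, $\mathbb E|X'|\ge(k-1)q/2$. For each outcome of the outer instance, the treatment of the inner jobs is again a deterministic online algorithm. So $\mathbb E|X''|\ge(k-1)q/2$ as well.

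Fix the outer and inner instances, and let $Z$ be the set of machines that the new jobs would use on tails. During the window of the new jobs, one machine can do at most $p^*+\eta+\e<p^*+2\eta$ units of work. Since $p^*\ge4\eta$, no two new jobs share a machine, and $|Z|=q$. By (b) for the inner instance, each job of $S''$ has at least $4\eta-\e>2\eta$ units left at time $\tau''$, and they are due before $d^*$. So it cannot share a machine with a new job, and $Z\cap X''=\emptyset$. Averaging over the coin, the number of machines used for $S$ is
\[
\frac{|X'\cup X''|+|X'\cup Z|}{2}\ \ge\ \frac{|X'|+|X'\cup X''\cup Z|}{2}\ \ge\ \frac{|X'|+|X''|+q}{2}.
\]
Its expectation is at least $kq/2$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:main}--\ref{thm:reject}]
Take $q=\lfloor m/2\rfloor\ge m/3$. Every instance of Lemma~\ref{lem:lower} is feasible on $m$ machines, and has $n\le q2^k$ and $P\le1/\delta_k\le2^{2^{k+2}}$. By averaging over its random choices, a randomized algorithm uses at least $kq/2\ge mk/6$ machines in expectation on one of these instances. Taking $\e=0$ proves Theorem~\ref{thm:main}.

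For Theorem~\ref{thm:speed}, take $k=\lfloor\log\log(1/\e)\rfloor-2$. Then $\delta_k\ge16\e$, so part (d) applies.

For Theorem~\ref{thm:reject}, take $k=\lfloor\log(1/\e)\rfloor$. At most $\e n\le q$ jobs are rejected. Giving each of them its own machine yields a unit-speed algorithm without rejections. Hence the original algorithm uses at least $kq/2-q$ machines.
\end{proof}

\section{Conclusion}

We have determined, up to constant factors, how many machines an online algorithm needs to meet all deadlines without migration, both at unit speed and at speed $1+\e$. Our constants are large, and we have not tried to optimize them. It would be interesting to know how the bounds change when each job may migrate a limited number of times, and whether the method extends to machines of different speeds.

\begin{thebibliography}{99}

\bibitem{AC} Y.~Azar and S.~Cohen. An improved algorithm for online machine minimization. \emph{Operations Research Letters} 46(1), 2018.

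\bibitem{CLT} H.-L.~Chan, T.-W.~Lam and K.-K.~To. Nonmigratory online deadline scheduling on multiprocessors. \emph{SIAM Journal on Computing} 34(3), 2005.

\bibitem{CMS14} L.~Chen, N.~Megow and K.~Schewior. New results on online resource minimization. arXiv:1407.7998, 2014.

\bibitem{CMS16} L.~Chen, N.~Megow and K.~Schewior. The power of migration in online machine minimization. In \emph{SPAA}, 2016.

\bibitem{CMS18} L.~Chen, N.~Megow and K.~Schewior. An $O(\log m)$-competitive algorithm for online machine minimization. \emph{SIAM Journal on Computing} 47(6), 2018.

\bibitem{CDGK} A.~R.~Choudhury, S.~Das, N.~Garg and A.~Kumar. Rejecting jobs to minimize load and maximum flow-time. In \emph{SODA}, 2015. arXiv:1410.1839.

\bibitem{GKL} A.~Gupta, A.~Kumar and J.~Li. Non-preemptive flow-time minimization via rejections. In \emph{ICALP}, 2018. arXiv:1805.09602.

\bibitem{Horn} W.~A.~Horn. Some simple scheduling algorithms. \emph{Naval Research Logistics Quarterly} 21(1), 1974.

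\bibitem{IMPS} S.~Im, B.~Moseley, K.~Pruhs and C.~Stein. An $O(\log\log m)$-competitive algorithm for online machine minimization. In \emph{RTSS}, 2017. arXiv:1708.09046.

\bibitem{Irani} S.~Irani. Coloring inductive graphs on-line. \emph{Algorithmica} 11(1), 1994.

\bibitem{KP} B.~Kalyanasundaram and K.~Pruhs. Eliminating migration in multi-processor scheduling. \emph{Journal of Algorithms} 38(1), 2001.

\bibitem{LMTST} G.~Lucarelli, B.~Moseley, N.~K.~Thang, A.~Srivastav and D.~Trystram. Online non-preemptive scheduling to minimize weighted flow-time on unrelated machines. In \emph{ESA}, 2018. arXiv:1804.08317.

\bibitem{MZ} N.~Megow and B.~Zondervan. The power of migration on identical machines is two. arXiv:2611.12034, 2026.

\bibitem{PSTW} C.~A.~Phillips, C.~Stein, E.~Torng and J.~Wein. Optimal time-critical scheduling via resource augmentation. \emph{Algorithmica} 32(2), 2002.

\bibitem{Saha} B.~Saha. Renting a cloud. In \emph{FSTTCS}, 2013.

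\end{thebibliography}

\end{document}
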